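\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,bm}
\numberwithin{equation}{section}

\newtheorem{propn}{Proposition}[section]
\newtheorem{thm}[propn]{Theorem}
\newtheorem{lemma}[propn]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[propn]{Definition}
\newtheorem{ex}[propn]{Example}
\newtheorem{rem}[propn]{Remark}

\newcommand{\Comp}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Hb}{\overline{\mathbb{H}}}
\newcommand{\cla}{\mathcal{A}}
\newcommand{\clc}{\mathcal{C}}
\newcommand{\clf}{\mathcal{F}}
\newcommand{\clo}{\mathcal{O}}
\newcommand{\clu}{\mathcal{U}}
\newcommand{\clx}{\mathcal{X}}
\newcommand{\z}{\bm{z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\bsr}{bsr}

\begin{document}

\title[Stable rank on the polydisc]{Stable rank and Serre's problem for bounded analytic functions on the polydisc}
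\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Treil and Tolokonnikov, $H^\infty(\D)$ has Bass stable rank one and each of its unimodular rows can be completed to an invertible matrix. We prove that for every $n\geq 2$ the stable rank of $H^\infty(\D^n)$ is infinite and that some unimodular row of length three cannot be completed. In particular, this algebra has finitely generated projective modules which are not free, and its maximal ideal space is infinite dimensional. The proof rests on an extremal problem for the supremum norm over distinguished varieties in the bidisc.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

This paper answers two questions about the algebra $H^\infty(\D^n)$ of bounded analytic functions on the polydisc: is its stable rank finite, and are its finitely generated projective modules free? To fix the terminology, let $\mathcal R$ be a commutative unital ring and write $a\cdot b=\sum_j a_jb_j$. A row $a\in\mathcal R^k$ is \textit{unimodular} if $a\cdot b=1$ for some $b\in\mathcal R^k$. A unimodular row $(a_1,\ldots,a_{k+1})$ is \textit{reducible} if
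\[
(a_1+g_1a_{k+1},\ldots,a_k+g_ka_{k+1})
\]
is unimodular for some $g\in\mathcal R^k$. The \textit{Bass stable rank} $\bsr\mathcal R$ is the least $k$ for which all unimodular rows of length $k+1$ are reducible, and is infinite if there is no such $k$ \cite{Ba}. The ring is \textit{Hermite} if every unimodular row is the first row of an invertible matrix. \textit{Serre's problem} for $\mathcal R$ asks whether all finitely generated projective $\mathcal R$-modules are free. A positive answer implies that $\mathcal R$ is Hermite.

In one variable the picture is complete. Treil \cite{Tr} proved that $\bsr H^\infty(\D)=1$. The algebra is Hermite by a result of Tolokonnikov (see \cite{To}), and Serre's problem has a positive answer \cite{Q,BS}. Su\'arez \cite{Su} showed that the maximal ideal space has covering dimension two. In control theory, the stable rank governs stabilization by stable controllers, and Serre's problem governs the existence of doubly coprime factorizations.

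In several variables, results are known for subalgebras whose maximal ideal space can be identified. The polydisc algebra has stable rank $\lfloor n/2\rfloor+1$ by Corach and Su\'arez \cite{CS}, and its finitely generated projective modules are free because $\overline{\D}^n$ is contractible (see \cite{BS}). Brudnyi \cite{Br} developed a theory of bounded analytic functions with relatively compact range in a Banach space, which applies to the closed tensor product of $n$ copies of $H^\infty(\D)$. See also the recent work \cite{BW}. For $H^\infty(\D^n)$ itself one has the lower bound $\lfloor n/2\rfloor+1$. To our knowledge, no better estimate was known, and finiteness of the stable rank, the Hermite property and Serre's problem were open for every $n\geq2$.

Each of these questions asks for a bounded analytic map which satisfies an open condition uniformly. This suggests the following notion.

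\begin{defn}\label{defn-obstructed}
Let $\Omega\subseteq\Comp^m$ be a bounded simply connected domain and let $\clu\subseteq\Comp^m\times\Comp^q$ be open. The pair $(\Omega,\clu)$ is \textit{obstructed} if there is a compact connected set $S\subseteq\Omega$ such that no continuous map $G:S\to\Comp^q$ has its graph in $\clu$.
\end{defn}

When $m$ is large, one does not expect maps from a two dimensional domain to detect such an obstruction. We show that they do: for every obstructed pair there is an analytic $f:\D^2\to\overline\Omega$ such that no analytic map of the form $(f,g)$ has relatively compact range in $\clu$ (see Theorem \ref{thm-lifting}). \textit{Our main results follow from this} (see Theorem \ref{thm-main}). For every $n\geq 2$,

(i) $\bsr H^\infty(\D^n)=\infty$, and

(ii) $H^\infty(\D^n)$ is not Hermite, and Serre's problem has a negative answer already in rank one.

The varieties in our proof are of the kind with which Barik, Das and Sarkar \cite{BDS}, following Agler and McCarthy \cite{AM}, sharpen the von Neumann inequality. They form the transfer function $\Phi$ of a finite unitary matrix, and replace the supremum over the polydisc by the supremum over the variety
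\begin{equation}\label{eq-variety}
V=\{(z,w):\det(wI-\Phi(z))=0\}.
\end{equation}
In two variables, unitarity forces $V$ to leave the bidisc through the torus. Our extremal problem also involves a supremum over such a variety. We prescribe the varieties first, construct maps $f$ which are constant on them, and then minimize $\sup_V|g|$.

Since $V$ leaves through the torus, small copies of one such problem can be inserted along the boundary of the variety of another. The maximum principle then forces $g$ to be constant on the variety of one of the copies, in the limit. Repeating this for many values of $f$ turns $g$ into a function of $f$, which the obstruction forbids. The induction treats one value at a time, and has the shape of the partite construction of Ne\v set\v ril and R\"odl \cite{NR} in Ramsey theory.

Section \ref{sec-examples} lists the obstructed pairs that we use. Section \ref{sec-prep} constructs analytic cut-off functions and homotopies. In Section \ref{sec-varieties} we connect and insert varieties, and in Section \ref{sec-main} we prove the main results.

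\section{Examples}\label{sec-examples}

The three obstructions below are classical. They go back to Vaserstein \cite{Va} (see also \cite{CS}), Raynaud \cite{Ra} and Swan \cite{Sw}. Throughout the paper, $|\cdot|$ is the Euclidean norm.

\begin{ex}\label{ex-rank}
Let $k\geq1$, and write the points of $\Comp^{2k}$ as $(a,b)$ with $a,b\in\Comp^k$. Set
\[
\Omega=\{(a,b):|a|<2,\ |b|<2\},\qquad \clu=\{(a,b,v)\in\Comp^{3k}:a+(1-a\cdot b)v\neq0\},
\]
and $S=\{(a,\bar a):|a|\leq1\}$. A continuous $G$ on $S$ with graph in $\clu$ would give a map $a\mapsto a+(1-|a|^2)G(a,\bar a)$ which has no zero on the closed ball and is the identity on the sphere. By Brouwer's theorem, $(\Omega,\clu)$ is obstructed.
\end{ex}

\begin{ex}\label{ex-row}
Let
\[
\Omega=\{(a,b)\in\Comp^3\times\Comp^3:\big||a|-1\big|<1/10,\ |b-\bar a|<1/10\}.
\]
This domain is homotopy equivalent to the five dimensional sphere $S=\{(a,\bar a):|a|=1\}$, and $|a\cdot b-1|<1/2$ on $\overline\Omega$. Let $\clu$ consist of all $(a,b,v)$, where $v$ is a $2\times3$ matrix and $\det\left[\begin{smallmatrix}a\\ v\end{smallmatrix}\right]\neq0$. By the Gram--Schmidt process, a continuous $G$ on $S$ with graph in $\clu$ would give a section of the principal bundle $U(3)\to S^5$. Then $U(3)$ would be homeomorphic to $S^5\times U(2)$. Since $\pi_4(U(3))=0$ and $\pi_4(U(2))=\mathbb Z/2$, the pair is obstructed.
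\end{ex}

\begin{ex}\label{ex-idem}
Let $S$ be the unit sphere of $\R^3$ and let $\Omega$ be its $1/10$-neighbourhood in $\Comp^3$. The formula
\[
e(\xi)=\frac12I+\frac{1}{2\sqrt{\xi\cdot\xi}}\begin{bmatrix}\xi_3&\xi_1-i\xi_2\\ \xi_1+i\xi_2&-\xi_3\end{bmatrix}
\]
defines an analytic rank one idempotent on $\{|\xi\cdot\xi-1|<1/2\}\supseteq\overline\Omega$. Set
\[
\clu=\{(\xi,v)\in\Comp^3\times\Comp^2:|\xi\cdot\xi-1|<1/2,\ e(\xi)v\neq0\}.
\]
Over $S$, the range of $e$ is the Hopf line bundle, which has no nowhere vanishing section. Hence $(\Omega,\clu)$ is obstructed.
\end{ex}

\section{Preparatory Results}\label{sec-prep}

We need only the simplest varieties of the form \eqref{eq-variety}. The transfer function $A+zBC(1-zD)^{-1}$ of a non-diagonal $2\times2$ unitary matrix $\left[\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right]$ is an automorphism of $\D$, and every automorphism arises in this way. For a direct sum of such matrices, \eqref{eq-variety} is a finite union of graphs of automorphisms.

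It is convenient to replace $\D$ by the upper half-plane $\Hp$. We write $\Hb$ for its closure in the Riemann sphere, $\z=(z,w)$ for points of $\Hb^2$, and call $(\R\cup\{\infty\})^2$ the torus. A \textit{disc} will mean a set
\[
\{(z,\vp(z)):z\in\Hp\}\qquad(\vp\in\operatorname{Aut}\Hp),
\]
and a \textit{variety} will mean a non-empty finite union of discs. Automorphisms of $\Hp^2$ are always taken from $\operatorname{Aut}\Hp\times\operatorname{Aut}\Hp$. They act transitively on discs.

Let $\cla$ be the algebra of bounded analytic functions on $\Hp^2$ which extend continuously to $\Hb^2$ with finitely many points of the torus removed. These are the \textit{singular points} of the function. \textsf{In Sections \ref{sec-prep} and \ref{sec-varieties}, $\Omega\subseteq\Comp^m$ is a fixed bounded simply connected domain.} Set
\[
\clf=\{f\in\cla^m:\overline{f(\Hp^2)}\subseteq\Omega\}.
\]

A scalar function is \textit{$\ve$-flat} if its values lie within $\ve$ of $[0,1]$. For $0<\kappa<1$ and $R>0$, the function
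\begin{equation}\label{eq-peak}
\omega(z,w)=\big(1+R(-iz)^\kappa+R(-iw)^\kappa\big)^{-1}
\end{equation}
is continuous on $\Hb^2$ and $2\kappa$-flat, because $|\arg(-iz)^\kappa|\leq\kappa\pi/2$. It equals $1$ at $(0,0)$, and it tends to $0$ uniformly outside each neighbourhood of that point as $R\to\infty$. Composing with automorphisms, we get such \textit{peak functions} at every point of the torus.

We also need flat functions which equal $1$ on a whole disc. Let $D$ be the graph of $\vp$. A \textit{gauge} for $D$ is a finite family of functions
\[
\ell(z,w)=\log\mu(w)-\log\mu(\vp(z)),
\]
where each $\mu$ is a M\"obius map with no zero or pole in $\Hp$, and the same branch of $\log\mu$ is used in both terms. The \textit{size} of the gauge is the function $X=\sum(\re\ell)^2$. The gauge has \textit{bound} $C_0$ if $\sum(\im\ell)^2\leq C_0$ on $\Hp^2$.

\begin{lemma}\label{lem-bump}
For each $C_0$ there is $C_1$ with the following property. Given $0<\kappa\leq1$ and an integer $d\geq0$, there is $\Lambda$ such that, if $D$ has a gauge with bound $C_0$ whose size satisfies $X\geq\Lambda$ on discs $B_1,\ldots,B_d$, then some $\theta\in\cla$ equals $1$ on $D$, vanishes on $B_1,\ldots,B_d$, and satisfies
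\[
|\theta-e^{-\kappa X}|\leq C_1\sqrt\kappa\,e^{-\kappa X/2}.
\]
In particular, $\theta$ is $C_1\sqrt\kappa$-flat, and
\begin{equation}\label{eq-bump}
|\theta|\leq(1+C_1)e^{-\kappa X/2},\qquad|1-\theta|\leq C_1\sqrt\kappa+\kappa X.
\end{equation}
\end{lemma}

\begin{proof}
Put $Q=\sum\ell^2$. Then $Q=0$ on $D$, and
\[
\re Q\geq X-C_0,\qquad|Q-X|\leq C_0+2\sqrt{C_0X}.
\]
Therefore
\[
|e^{-\kappa Q}-e^{-\kappa X}|\leq e^{C_0}\kappa|Q-X|e^{-\kappa X}\leq C\sqrt\kappa\,e^{-\kappa X/2},
\]
where $C$ depends only on $C_0$. Let $B_j$ be the graph of $\psi_j$, and define
\[
\theta(z,w)=e^{-\kappa Q(z,w)}\prod_{j=1}^d\Big(1-\frac{Q(z,w)}{Q(z,\psi_j(z))}\Big).
\]
This function has the required values on the discs. The denominators have modulus at least $\Lambda-C_0$, and $|Q|^je^{-\kappa X/2}$ is bounded in terms of $j$, $\kappa$ and $C_0$. Hence $|\theta-e^{-\kappa Q}|\leq\sqrt\kappa\,e^{-\kappa X/2}$ when $\Lambda$ is large.

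It remains to check that $\theta\in\cla$. Each $\ell$ extends continuously, with values in $\Comp\cup\{\infty\}$, to all points of $\Hb^2$ except the finitely many points of the torus where both of its terms are infinite. If some $\ell$ tends to $\infty$, then so does $X$. Thus $Q^je^{-\kappa Q}\in\cla$ for all $j\geq0$. Also, $\ell(z,\psi_j(z))$ is a logarithm of a rational function, so it extends continuously to a map $\Hb\to\Comp\cup\{\infty\}$. Hence $1/Q(z,\psi_j(z))$ is continuous on $\Hb$.
\end{proof}

We call $\theta$ a \textit{cut-off for $D$ with parameter $\kappa$}. Since $\Omega$ need not be convex, cut-offs will be substituted into homotopies.

\begin{lemma}\label{lem-homotopy}
Let $f\in\clf$, $c\in\Omega$, and let $K\subseteq\Hb^2$ be a compact set containing no singular point of $f$. There is a polynomial $H(\z,s)$ in $s$, whose coefficients lie in $\cla^m$ and have no singular point in $K$, such that
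\[
H(\cdot,0)=c,\qquad H(\cdot,1)=f,\qquad H(K\times[0,1])\subseteq\Omega.
\]
Either one of the following can be arranged in addition.

\textup{(a)} If $f=c$ on a disc $D$, then $H(\z,s)=c$ for all $\z\in D$ and all $s$.

\textup{(b)} If $f=c$ on a finite subset $P\subseteq K$ of the torus and $\rho>0$, then $|H-c|<\rho$ on $P\times[0,1]$.
\end{lemma}

\begin{proof}
Identify $\Hp^2$ with $\D^2$, in case (a) so that $D$ is the diagonal. Consider the path $f_s(\z)=f(s\z)$. If $f(0)\neq c$, precede it by a path of constants in $\Omega$ from $c$ to $f(0)$, and reparametrize. The map $(\z,s)\mapsto f_s(\z)$ is continuous from $K\times[0,1]$ to $\Omega$. For large $\nu$, the Bernstein polynomial
\[
H(\cdot,s)=\sum_{j=0}^\nu\binom\nu js^j(1-s)^{\nu-j}f_{j/\nu}
\]
proves the first assertion and (a).

For (b), let $p\in P$. The loop $H(p,\cdot)$ is contractible in $\Omega$. So there is a continuous $G_p:[0,1]^2\to\Omega$ with $G_p(s,0)=H(p,s)$ and $G_p=c$ on the other three sides. The function $G_p(s,t)-c-(1-t)(H(p,s)-c)$ vanishes on the boundary of the square, and is therefore a uniform limit of polynomials divisible by $s(1-s)t(1-t)$. Thus we may take $G_p$ to be a polynomial. With peak functions $\omega_p$ at the points $p$, put
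\[
\tilde H(\z,s)=H(\z,s)+\sum_{p\in P}\big(G_p(s,\omega_p(\z))-G_p(s,0)\big).
\]
Then $\tilde H=H$ for $s=0,1$. Take each $\omega_p$ very flat, and very small outside a small neighbourhood of $p$. For $s\in[0,1]$, the value $\tilde H(\z,s)$ is then as close as we wish to $G_p(s,\omega_p(\z))$ in that neighbourhood, and to $H(\z,s)$ outside all of these neighbourhoods. Hence $\tilde H$ has the required properties.
\end{proof}

The coefficients of $H$ are bounded. So $H(\z,s)$ is Lipschitz in $s$ on bounded sets, uniformly in $\z\in\Hp^2$. We use this repeatedly below.

\section{Varieties in the level sets of maps in $\clf$}\label{sec-varieties}

Fix distinct points $c_1,\ldots,c_k\in\Omega$, and write $c=c_k$.

\begin{defn}
A \textit{configuration} is a tuple $\clc=(f;V_1,\ldots,V_k)$, where $f\in\clf$ and each $V_i$ is a variety on which $f=c_i$.
\end{defn}

This section provides two operations on configurations. The first makes the last variety connected.

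\begin{lemma}\label{lem-connect}
Let $(f;V_1,\ldots,V_k)$ be a configuration. Then $f$ is a locally uniform limit of maps $f'$ which belong to configurations $(f';V_1,\ldots,V_{k-1},V_k')$ with $V_k'\supseteq V_k$ connected.
\end{lemma}

\begin{proof}
Call the discs in $V_1,\ldots,V_k$ \textit{old}. Let $D_1,\ldots,D_r$ be the discs in $V_k$, with $D_j$ the graph of $\vp_j$. After a generic real translation of $z$, the automorphisms defining the old discs take distinct finite values at $0$, and the sets
\[
\Gamma_j=(\{0\}\times\Hb)\cup(\Hb\times\{b_j\}),\qquad b_j=\vp_j(0),
\]
contain no singular point of $f$. Put $p_j=(0,b_j)$, so that $f(p_j)=c$.

For $\ve>0$, let $E_j$ be the graph of $\vp_j^\ve(z)=(b_jz-\ve)/(z+\ve b_j)$. Its equation is
\begin{equation}\label{eq-E}
(z+\ve b_j)(w-b_j)=-\ve(1+b_j^2).
\end{equation}
All the $E_j$ pass through $(i\ve,i)$. Substitute $w=\vp_j(z)$ and $z=\sqrt\ve\,\zeta$ in \eqref{eq-E}, divide by $\ve$, and let $\ve\to0$. The limiting equation $\vp_j'(0)\zeta^2=-(1+b_j^2)$ has a root in $\Hp$. By Hurwitz's theorem, $E_j$ meets $D_j$ for small $\ve$. Hence $V_k'=V_k\cup E_1\cup\dots\cup E_r$ is connected.

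We next define a gauge for $E_j$. Its first member comes from $\mu(w)=w-b_j$. Now let $B\neq D_j$ be an old disc, the graph of $\psi$. Represent $\psi^{-1}\circ\vp_j^1$ by $\left[\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right]\in SL_2(\R)$. Since $\psi(0)\neq b_j=\vp^1_j(\infty)$, we have $\alpha\neq0$. The trace $\alpha\ve^{-1/2}+\delta\ve^{1/2}$ of $\psi^{-1}\circ\vp_j^\ve$ therefore tends to infinity in modulus. So there are $\mu\in\operatorname{Aut}\Hp$ and $\lambda>1$ with
\[
\mu\circ\psi=\lambda\,\mu\circ\vp_j^\ve,
\]
and $\lambda\to\infty$ as $\ve\to0$. We include the member given by this $\mu$; it equals $\log\lambda$ on $B$. The resulting gauge has a bound independent of $\ve$. As $\ve\to0$, its size $X_j$ tends to infinity uniformly on each old disc other than $D_j$ and, by \eqref{eq-E}, uniformly outside each neighbourhood of $\Gamma_j$.

Choose $\rho>0$ such that the closed ball of radius $2\rho$ about $c$ lies in $\Omega$. Let $K$ be a compact neighbourhood of $\bigcup\Gamma_j$ without singular points of $f$. Take $H$ from Lemma \ref{lem-homotopy}(b) with $P=\{p_1,\ldots,p_r\}$, and an open set $U\supseteq P$ with $|H-c|<\rho$ on $U\times[0,1]$.

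Let $\kappa$ be small, and then let $\ve$ be small in terms of $\kappa$. Let $\theta_j$ and $\theta_j^+$ be cut-offs for $E_j$, with parameters $\kappa$ and $\kappa^3$, which vanish on all old discs other than $D_j$. Let $1-T_j$ be a cut-off for $D_j$ with parameter $\kappa$, for the gauge given by $\mu(w)=w-b_j$ alone. That gauge has size $\log^2|(w-b_j)/(\vp_j(z)-b_j)|$. So $T_j$, which does not depend on $\ve$, tends to $1$ at every point of $\Gamma_j\setminus\{p_j\}$. Define
\[
\sigma=\prod_j(1-\theta_j),\qquad\tau=\prod_j(1-T_j\theta_j^+),\qquad f'=c+\sigma\,\big(H(\cdot,\tau)-c\big).
\]
We have $\tau=1$ on all old discs, $\sigma=1$ on $V_1,\ldots,V_{k-1}$, and $\sigma=0$ on each $E_j$. Thus $f'$ has the required values on all the varieties. As $\ve\to0$, both $\sigma$ and $\tau$ tend to $1$, and so $f'\to f$, uniformly outside $K$ and on compact subsets of $\Hp^2$.

It remains to locate $f'(\z)$ for $\z\in K\cap\Hp^2$. Both $\sigma$ and $\tau$ are $O(\sqrt\kappa)$-flat. There are three cases.
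\begin{itemize}
\item If $\z\in U$, then $|f'(\z)-c|<2\rho$.
\item If $X_j(\z)>\kappa^{-2}$ for all $j$, then $\sigma(\z)=1+O(\kappa)$. So $f'(\z)$ is within $O(\sqrt\kappa)$ of $H(K\times[0,1])$.
\item If $\z\notin U$ and $X_j(\z)\leq\kappa^{-2}$ for some $j$, then $\theta_j^+(\z)=1+O(\kappa)$ by \eqref{eq-bump}. For small $\ve$, the point $\z$ is so close to $\Gamma_j\setminus U$ that $|T_j(\z)-1|<\kappa$. Hence $\tau(\z)=O(\kappa)$ and $f'(\z)=c+O(\kappa)$.
\end{itemize}
Therefore $f'\in\clf$.
\end{proof}

The second operation inserts copies of one configuration along a disc of another. It is essential that the constant $A$ does not depend on the receiving configuration.

\begin{thm}\label{thm-insert}
Let $\clc=(f;V_1,\ldots,V_k)$ be a configuration, $p\in V_k$, $K_0\subseteq\Hp^2$ compact, and $\eta>0$. There is a constant $A>0$ with the following property. Given a configuration $\clc^0=(f^0;V_1^0,\ldots,V_k^0)$, a disc $D^0\subseteq V_k^0$, a compact set $K'\subseteq\Hp^2$ and $\eta'>0$, there exist a configuration $(f';V_1',\ldots,V_k')$ and a finite set $\mathcal G$ of automorphisms such that:

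\textup{(i)} $V_i^0\subseteq V_i'$ for all $i$, and $|f'-f^0|<\eta'$ on $K'$;

\textup{(ii)} for each $\gamma\in\mathcal G$, we have $\gamma(p)\in D^0$, $\gamma(V_i)\subseteq V_i'$ for all $i$, and $|f'\circ\gamma-f|<\eta$ on $K_0$;

\textup{(iii)} for each harmonic function $h\geq0$ on $D^0$,
\[
\min_{\gamma\in\mathcal G}h(\gamma(p))\leq A\,h(\z)\qquad(\z\in K'\cap D^0).
\]
\end{thm}

\begin{proof}
\textit{Step 1: normalizations.} We may assume that $p=(i,i)$ and that the diagonal $\Delta$ is a disc of $V_k$. Let $D_1,\ldots,D_r$ be the other discs of $\clc$; if there are none, take any one disc other than $\Delta$. Apply a generic rotation about $i$ to both variables. Then $D_j$ has an equation
\[
(z-a_j)(w-b_j)=-\lambda_j\qquad(a_j,b_j\in\R,\ \lambda_j>0),
\]
and all singular points of $f$ lie in the open set
\[
\{\z\in\Hb^2:z\neq\infty,a_1,\ldots,a_r\ \text{and}\ w\neq\infty,b_1,\ldots,b_r\}.
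\]
Inside this set, choose a compact neighbourhood $K_1$ of $K_0$ and of the singular points. Let $K$ be the closure of $\Hb^2\setminus K_1$, and take $H$ from Lemma \ref{lem-homotopy}(a) for $f$, $K$ and $\Delta$. Choose $0<\rho<\eta$ so that $\Omega$ contains the closed $\rho$-neighbourhood of
\[
\Omega_0=\overline{f(\Hp^2)}\cup H(K\times[0,1]).
\]

Normalize $\clc^0$ so that $D^0=\Delta$, and let its other discs be the graphs of $\psi_1,\ldots,\psi_d$. Remove from $\R$ the coordinates of the singular points of $f^0$. Remove also the points at which two of the maps $\mathrm{id},\psi_1,\ldots,\psi_d$ agree or one is infinite, and do the same for their inverses. Only finitely many points are removed. In what remains, choose a finite union $J$ of compact intervals whose harmonic measure exceeds $1/2$ at every $z$ with $(z,z)\in K'$, and a compact neighbourhood $J'$ of $J$.

For large $L$ and $N$, set
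\[
\mathcal T=L\mathbb Z\cap NJ',\qquad\gamma_t(z,w)=(z+t,w+t),\qquad D_{t,j}=\gamma_t(D_j)\quad(t\in\mathcal T).
\]
We dilate $\clc^0$ by the factor $N$. Its map becomes $f^0(\z/N)$, the set $K'$ becomes $NK'$, and its discs other than $\Delta$ become the graphs $B_l$ of $z\mapsto N\psi_l(z/N)$. It suffices to prove the theorem in these coordinates, with $\mathcal G=\{\gamma_t:t\in\mathcal T\}$.

The number $L$ will be fixed in Step 3, independently of $\clc^0$, $D^0$, $K'$ and $\eta'$. The number $N$ is chosen last, and is always large in terms of all other data. In Steps 2 and 3, the constants $C$, $C_0$ and those implied by $O(\cdot)$ depend only on $\clc$, $K_1$ and $H$. Constants $C'$ may also depend on $\clc^0$ and $J'$.

\smallskip
\textit{Step 2: gauges.} Fix $D=D_{t,j}$. Write its equation as $(z-a)(w-b)=-\lambda$, or as $w=\vp(z)$. We mark the points of the torus where other discs cross it.

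Let $D'=D_{t',j'}$, $t'\neq t$, have equation $(z-a')(w-b')=-\lambda'$, and put $T=|t-t'|\geq L$. The system
\[
x=a-\frac{\lambda}{y-b},\qquad y=b'-\frac{\lambda'}{x-a'}
\]
has a real solution with
\begin{equation}\label{eq-cross}
x=a+O(1/T),\qquad y=b'+O(1/T),
\end{equation}
because the composite of the two maps sends $[a-1,a+1]$ into itself. We mark $(x,y)$ as a \textit{vertical} crossing of $D$ and a \textit{horizontal} crossing of $D'$.

Similarly, $|N\psi_l(x/N)-b|\geq N/C'$ for $|x-a|\leq1$, by the choice of $J'$. So $D$ and $B_l$ have a common boundary point $(x,y)$ with $|x-a|\leq C'/N$ and $|y-b|\geq N/C'$. We mark it as a vertical crossing of $D$. Interchanging the variables gives a horizontal crossing of $D$ with $B_l$.

By the choice of $J'$, a unit interval contains the ordinates $y$ of at most $r+1$ vertical crossings of $D$. All these ordinates satisfy $|y-t|\geq L-C$. The same holds for the abscissas of the horizontal crossings.

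For $\zeta\in\Hp$, put $u(\zeta)=\log(1+i/\zeta)$. Since $\re(i/\zeta)>0$,
\begin{equation}\label{eq-u}
|\im u(\zeta)|\leq\pi/2,\qquad|u(\zeta)|\leq1/|\zeta|.
\end{equation}
The gauge for $D$ consists of $\ell_0=\log(w-b)-\log(\vp(z)-b)$ and the functions
\begin{align*}
&u(w-y)-u(\vp(z)-y)&&\text{for each vertical crossing }(x,y),\\
&u(\vp^{-1}(w)-x)-u(z-x)&&\text{for each horizontal crossing }(x,y).
\end{align*}
Denote its size by $X_{t,j}$, and note that
\begin{equation}\label{eq-l0}
\re\ell_0=\log\big(|z-a|\,|w-b|/\lambda\big).
\end{equation}
By \eqref{eq-u} and the spacing of the crossings, all these gauges have a common bound $C_0$. On $\gamma_t(K_1)$, the numbers $z,w,\vp(z),\vp^{-1}(w)$ stay within $C$ of $t$, and $\re\ell_0$ is bounded. So, for large $L$,
\begin{equation}\label{eq-near}
X_{t,j}\leq C\quad\text{on }\gamma_t(K_1).
\end{equation}

We claim that, for large $L$ and $N$,
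\begin{align}
X_{t,j}+X_{t',j'}&\geq\tfrac19\log^2|t-t'|&&\text{on }\Hp^2\quad(t\neq t'),\label{eq-apart}\\
X_{t,j}&\geq\tfrac19\log^2N&&\text{on each }B_l.\label{eq-base}
\end{align}
Both rest on the following estimate. Let $R\geq1$, let $(x,y)$ be a vertical crossing of $D$, and suppose that $X_{t,j}(z,w)\leq\log^2R$ and $|w-y|\leq1/(2R)$. Since
\[
\frac{|\zeta|}{1+|\zeta|}\leq e^{-\re u(\zeta)}\leq|\zeta|,
\]
we get $|\vp(z)-y|\leq2R|w-y|\leq1$. Therefore
\begin{equation}\label{eq-arm}
|z-x|=\frac{\lambda\,|\vp(z)-y|}{|\vp(z)-b|\,|y-b|}\leq\frac{4\lambda R}{|y-b|^2}\,|w-y|.
\end{equation}
At a horizontal crossing, the same holds with the variables interchanged.

Suppose that \eqref{eq-apart} fails at $(z,w)$, and put $R=T^{1/3}$. By \eqref{eq-l0}, both $|z-a||w-b|$ and $|z-a'||w-b'|$ are at most $CR$. By symmetry, assume that $|z-a'|\geq|z-a|$. We obtain in turn
\[
|z-a'|\geq T/3,\quad|w-b'|\leq CR/T,\quad|w-b|\geq T/2,\quad|z-a|\leq CR/T.
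\]
For the crossing \eqref{eq-cross}, both $|z-x|$ and $|w-y|$ are thus at most $CR/T\leq1/(2R)$. Applying \eqref{eq-arm} to $D$ and to $D'$ gives $|z-x|\leq(CR/T^2)^2|z-x|$. This is impossible for large $L$, because $z$ is not real.

Suppose that \eqref{eq-base} fails at $(z,w)\in B_l$, and put $R=N^{1/3}$. By symmetry, assume that $|z-a|\leq|w-b|$. Then $|z-a|\leq C\sqrt R$ by \eqref{eq-l0}. Hence $|w-b|\geq N/C'$, and so $|z-a|\leq C'R/N$. Let $(x,y)$ be the vertical crossing of $D$ with $B_l$. Since $\psi_l'$ is bounded near $J'$,
\[
|w-y|\leq C'|z-x|\leq1/(2R).
\]
Now \eqref{eq-arm} gives $|z-x|\leq C'RN^{-2}|z-x|$, which is again impossible. This proves the claim.

Put $X_t=\min_jX_{t,j}$ and $X_*=\min_tX_t$. At a given point, let $t_0$ be an index with $X_{t_0}=X_*$. By \eqref{eq-apart}, $X_t\geq\frac1{18}\log^2|t-t_0|$ for $t\neq t_0$. Consequently, for every $\kappa>0$,
\begin{equation}\label{eq-sum}
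\sum_{t\neq t_0}e^{-\kappa X_t/4}\leq\delta(\kappa,L):=2\sum_{\nu\geq1}e^{-\kappa\log^2(\nu L)/72}<\infty.
\end{equation}
For fixed $\kappa$, we have $\delta(\kappa,L)\to0$ as $L\to\infty$.

\smallskip
\textit{Step 3: the copies.} By \eqref{eq-base} and Lemma \ref{lem-bump}, each $D_{t,j}$ has a cut-off $\theta_{t,j}$ with parameter $\kappa$ which vanishes on all the $B_l$. The function $\theta_t=1-\prod_j(1-\theta_{t,j})$ equals $1$ on $D_{t,1},\ldots,D_{t,r}$ and vanishes on the $B_l$. It is $O(\sqrt\kappa)$-flat, and
\begin{equation}\label{eq-theta}
|\theta_t|\leq Ce^{-\kappa X_t/2},\qquad|1-\theta_t|\leq C(\sqrt\kappa+\kappa X_t).
\end{equation}
Write $\delta=\delta(\kappa,L)$, which we take to be small. Define
\[
Z=\prod_s(1-\theta_s)+\sum_t\theta_t\prod_{s\neq t}(1-\theta_s),\qquad\chi_t=\frac{\theta_t}{Z}\prod_{s\neq t}(1-\theta_s),
\]
where $s$ and $t$ run through $\mathcal T$, and put $\chi=\sum_t\chi_t$. By \eqref{eq-sum} and \eqref{eq-theta}, $Z=1+O(\delta)$. Hence $\chi_t\in\cla$, and
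\begin{equation}\label{eq-chi}
\chi_{t_0}=\theta_{t_0}+O(\delta),\qquad\sum_{t\neq t_0}|\chi_t|=O(\delta),\qquad\sum_t|\chi_t|\leq Ce^{-\kappa X_*/4}.
\end{equation}
On $D_{t,j}$ we have $\chi_t=1$ and $\chi_s=0$ for $s\neq t$. On $B_l$, all the $\chi_t$ vanish. Set
\[
F(\z)=c+\sum_t\big(H(\gamma_t^{-1}\z,\chi_t(\z))-c\big).
\]
Since $H(\cdot,0)=c$, it follows from \eqref{eq-chi} that
\[
F(\z)=H(\gamma_{t_0}^{-1}\z,\theta_{t_0}(\z))+O(\delta).
\]
If $\z\in\gamma_t(K_1)$, then $t_0=t$ for large $L$, by \eqref{eq-near} and \eqref{eq-apart}. In this case \eqref{eq-theta} gives $F(\z)=f(\gamma_t^{-1}\z)+O(\sqrt\kappa+\delta)$. At all other points $\gamma_{t_0}^{-1}\z\in K$, and $F(\z)$ is within $O(\sqrt\kappa+\delta)$ of $H(K\times[0,1])$. We now fix $\kappa$, and then $L$, so that
\begin{equation}\label{eq-F}
|1-\chi|\leq2,\qquad\operatorname{dist}(F,\Omega_0)<\rho/2,\qquad|F\circ\gamma_t-f|<\rho/2\ \text{ on }K_0.
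\end{equation}
These choices depend only on $\clc$, $p$, $K_0$ and $\eta$.

\smallskip
\textit{Step 4: making room.} The discs $D_{t,j}$ reach far from $\Delta$, into regions where $f^0$ is not close to $c$. We construct a function $\tau$ which deforms $f^0$ to $c$ there. From now on, implied constants may depend on all the data fixed so far and on the homotopy $H^0$ below.

Let $K^0$ be a compact neighbourhood of $(J'\times\Hb)\cup(\Hb\times J')$ without singular points of $f^0$. Take $H^0$ from Lemma \ref{lem-homotopy}(a) for $f^0$, $K^0$ and $\Delta$. By continuity, $(0,0)$ has a bounded neighbourhood $U$ in $\Hb^2$ such that
\begin{equation}\label{eq-U}
|H^0((x,x)+\z,s)-c|<\rho/8\qquad(x\in J',\ \z\in U,\ 0\leq s\leq1).
\end{equation}
Let $\ve>0$. By \eqref{eq-chi} there is $R_0$, larger than the constant in \eqref{eq-near}, such that $\sum_t|\chi_t|<\ve$ wherever $X_*>R_0$. Choose $\kappa^+>0$ with $\sqrt{\kappa^+}+\kappa^+R_0<\ve$, and define $\theta_t^+$ in the same way as $\theta_t$, with parameter $\kappa^+$. Take an $\ve$-flat function $\omega$ as in \eqref{eq-peak}, with $|\omega|<\ve$ outside $U$. Put
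\[
T_t(\z)=1-\omega\big(N^{-1}\gamma_t^{-1}\z\big),\qquad\tau=1-\sum_tT_t\theta_t^+.
\]
Then $\tau\in\cla$, and $\tau=1$ on each $B_l$. We claim that
\begin{equation}\label{eq-tau}
\tau=1-T_{t_0}\theta_{t_0}^++o(1)\qquad(N\to\infty),
\end{equation}
uniformly on $\Hp^2$.

Let $R>0$. By \eqref{eq-sum} and \eqref{eq-theta}, the indices $t\neq t_0$ with $X_t>R$ contribute at most $Ce^{-\kappa^+R/4}\delta(\kappa^+,L)$, which is small for large $R$. Suppose that $t\neq t_0$ and $X_t\leq R$. Then $X_{t_0}\leq R$ as well. By \eqref{eq-apart}, $|t-t_0|$ is bounded in terms of $R$, and so is the number of such $t$. By \eqref{eq-l0}, the products $|z-a||w-b|$ and $|z-a'||w-b'|$ are bounded in terms of $R$, for some discs $D_{t,j}$ and $D_{t_0,j'}$. Since $|a-a'|\geq1$ and $|b-b'|\geq1$, it follows that $|z-t|+|w-t|$ is bounded in terms of $R$. Thus $T_t(\z)\to0$, uniformly over these points and indices. This proves \eqref{eq-tau}. In particular, $\tau$ is $O(\ve)$-flat for large $N$.

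\smallskip
\textit{Step 5: conclusion.} Define
\[
f'(\z)=F(\z)+(1-\chi(\z))\big(H^0(\z/N,\tau(\z))-c\big).
\]
Then $f'\in\cla^m$. Moreover, $f'=c$ on $\Delta$, $f'=f\circ\gamma_t^{-1}$ on $D_{t,j}$, and $f'=f^0(\cdot/N)$ on $B_l$. Hence $f'=c_i$ on
\[
V_i'=NV_i^0\cup\bigcup_t\gamma_t(V_i).
\]

Suppose that $X_*(\z)\leq R_0$. If $N^{-1}\gamma_{t_0}^{-1}\z\in U$, then \eqref{eq-U} applies with $x=t_0/N$. Otherwise $T_{t_0}(\z)$ and $\theta_{t_0}^+(\z)$ are both $1+O(\ve)$, so that $\tau(\z)=O(\ve)$. In either case, $|H^0(\z/N,\tau(\z))-c|<\rho/4$ for small $\ve$. By \eqref{eq-F}, $|f'(\z)-F(\z)|<\rho/2$, and $f'(\z)$ is within $\rho$ of $\Omega_0$. By \eqref{eq-near}, this case includes all points of $\gamma_t(K_0)$, and (ii) follows.

Suppose that $X_*(\z)>R_0$. Then $f'(\z)=H^0(\z/N,\tau(\z))+O(\ve)$. If $\z/N\in K^0$, this is within $O(\ve)$ of $H^0(K^0\times[0,1])$. Outside $NK^0$, and also on $NK'$, formula \eqref{eq-l0} shows that $X_*\to\infty$ uniformly as $N\to\infty$. On these sets $\tau\to1$, and $f'(\z)=f^0(\z/N)+O(\ve)$. Taking $\ve$ small and then $N$ large, we obtain $f'\in\clf$ and (i).

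Finally, identify $\Delta$ with $\Hp$, let $h\geq0$ be harmonic, and let $(z,z)\in K'$. For large $N$, the set $NJ+i$ has harmonic measure at least $1/2$ at $Nz$ in the half-plane $\Hp+i$. So $h(x+i)\leq2h(Nz)$ for some $x\in NJ$. There is $t\in\mathcal T$ with $|t-x|\leq L$. By Harnack's inequality, $h(t+i)\leq A\,h(Nz)$, where $A$ depends only on $L$. This is (iii).
\end{proof}

\section{Stable rank and projective modules of $H^\infty(\D^n)$}\label{sec-main}

Let $\Omega$ and $\clf$ be as above, and let $\clx\subseteq\Comp^m\times\Comp^q$ be compact. A \textit{lift} to $\clx$ of an analytic map $f:\Hp^2\to\overline\Omega$ is an analytic $g:\Hp^2\to\Comp^q$ such that $(f,g)$ takes values in $\clx$. If $f_\nu\to f$ locally uniformly and $g_\nu$ is a lift of $f_\nu$, then, by Montel's theorem, a subsequence of $(g_\nu)$ converges locally uniformly to a lift of $f$.

We now come to the extremal problem on varieties.

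\begin{thm}\label{thm-constant}
Suppose that every $f\in\clf$ has a lift to $\clx$. Then, for all distinct $c_1,\ldots,c_k\in\Omega$ and every configuration $(f;V_1,\ldots,V_k)$, the map $f$ has a lift which is constant on each $V_i$.
\end{thm}

\begin{proof}
We use induction on $k$; the case $k=0$ is the hypothesis. Call a lift \textit{admissible} if it is constant on each of the first $k-1$ varieties. By the induction hypothesis, every configuration $\clc$ has an admissible lift. Set
\[
\beta(\clc)=\min\Big\{\sup_{V_k}|g|:g\text{ admissible for }\clc\Big\},\qquad\beta=\sup_{\clc}\beta(\clc).
\]
The minimum exists by Montel's theorem, and $\beta$ is finite because $\clx$ is bounded.

Fix $\clc=(f;V_1,\ldots,V_k)$. By Lemma \ref{lem-connect} and Montel's theorem, we may assume that $V_k$ is connected. Fix $p\in V_k$, a compact set $K_0\subseteq\Hp^2$ and $\eta>0$, and take $A$ from Theorem \ref{thm-insert}. Then choose a configuration $\clc^0$ with
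\[
\beta(\clc^0)>\beta-\eta/A.
\]
There are a compact set $K'$ and $\eta'>0$ with the following property: if $|f'-f^0|<\eta'$ on $K'$ and $g$ is a lift of $f'$ which is constant on each of $V_1^0,\ldots,V_{k-1}^0$, then
\begin{equation}\label{eq-forced}
|g(\z_0)|>\beta-\eta/A\quad\text{for some }\z_0\in K'\cap V_k^0.
\end{equation}
Indeed, otherwise a limit of lifts would show that $\beta(\clc^0)\leq\beta-\eta/A$.

Apply Theorem \ref{thm-insert} once for each disc of $V_k^0$, always inserting $\clc$ into the configuration obtained so far. At each step, use a compact set containing $K'$ and all earlier sets $\gamma(K_0)$, and a tolerance so small that the earlier strict inequalities persist. We end with a configuration $\clc'$ for which (i)--(iii) of that theorem hold for every disc of $V_k^0$, with the same constant $A$.

Since $\beta(\clc')\leq\beta$, there is an admissible lift $g$ for $\clc'$ with $|g|\leq\beta$ on $V_k'$. Take $\z_0$ as in \eqref{eq-forced}, a disc $D^0\subseteq V_k^0$ through $\z_0$, and a unit vector $v$ with $\langle g(\z_0),v\rangle=|g(\z_0)|$. The function
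\[
h=\beta-\re\langle g,v\rangle
\]
is harmonic and non-negative on $D^0$, and $h(\z_0)<\eta/A$. So one of the inserted automorphisms $\gamma$ satisfies $h(\gamma(p))<\eta$. Now $g\circ\gamma$ is a lift of $f'\circ\gamma$ which is constant on each of $V_1,\ldots,V_{k-1}$, and
\[
\sup_{K_0}|f'\circ\gamma-f|<\eta,\qquad\sup_{V_k}|g\circ\gamma|\leq\beta,\qquad|g(\gamma(p))|>\beta-\eta.
\]
Let $K_0$ exhaust $\Hp^2$ and let $\eta\to0$. In the limit we get an admissible lift $\tilde g$ for $\clc$ with
\[
\sup_{V_k}|\tilde g|=|\tilde g(p)|=\beta.
\]
By the maximum principle, $\tilde g$ is constant on every disc of $V_k$ on which $|\tilde g|$ attains the value $\beta$. Since $V_k$ is connected, $\tilde g$ is constant on $V_k$.
\end{proof}

\begin{lemma}\label{lem-section}
Suppose that every $f\in\clf$ has a lift to $\clx$. Let $S\subseteq\Omega$ be compact and connected, and let $\clu\supseteq\clx$ be open. Then some continuous $G:S\to\Comp^q$ has its graph in $\clu$.
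\end{lemma}

\begin{proof}
Let $R$ be large, and let $\eta$ be small in terms of $R$. Cover $S$ by open balls of radius $\eta$ with distinct centres $c_1,\ldots,c_k\in S$. Call two centres \textit{adjacent} if their distance is less than $2\eta$. Since $S$ is connected, there is a walk $\xi_0,\ldots,\xi_\nu$ along adjacent centres which visits every centre and traverses every adjacent pair. Put $\xi_j=\xi_0$ for $j<0$ and $\xi_j=\xi_\nu$ for $j>\nu$, and define
\[
W(\zeta)=\sum_{j\in\mathbb Z}\xi_j\Big(\frac{\sin\pi(\zeta-j)}{\pi(\zeta-j)}\Big)^2\qquad(|\im\zeta|\leq R).
\]
The weights sum to $1$ and are bounded by $C_R/(1+|\zeta-j|^2)$. Thus $W(j)=\xi_j$, and $W$ has limits at both ends of the strip. Comparing with the nearest integer, we get
\[
\operatorname{dist}(W(\zeta),S)\leq C_R'\sum_{j\in\mathbb Z}\frac{\min(\operatorname{diam}S,\,2\eta|j|)}{1+j^2},
\]
which tends to $0$ with $\eta$. Hence the map
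\[
f(z,w)=W\Big(\frac R\pi(\log w-\log z)\Big)
\]
belongs to $\clf$; its only possible singular points are $(0,0)$ and $(\infty,\infty)$. It equals $\xi_j$ on the disc $w=e^{\pi j/R}z$. Let $V_i$ be the union of these discs over all $0\leq j\leq\nu$ with $\xi_j=c_i$.

By Theorem \ref{thm-constant}, $f$ has a lift $g$ with a constant value $v_i$ on each $V_i$. Then $(c_i,v_i)\in\clx$. Also $|g|\leq M$, where $M$ depends only on $\clx$. Integrating the Cauchy estimate $|\partial_wg(i,iy)|\leq M/y$, we obtain
\[
|v_i-v_{i'}|\leq\pi M/R\quad\text{whenever $c_i$ and $c_{i'}$ are adjacent}.
\]
Let $G=\sum_i\alpha_iv_i$, where $\{\alpha_i\}$ is a partition of unity on $S$ subordinate to the balls. The graph of $G$ lies within $\eta+\pi M/R$ of $\clx$, and therefore in $\clu$.
\end{proof}

\begin{thm}\label{thm-lifting}
Let $(\Omega,\clu)$ be an obstructed pair. There is an analytic map $f:\D^2\to\overline\Omega$ such that, for every analytic $g:\D^2\to\Comp^q$, the range of $(f,g)$ is not contained in a compact subset of $\clu$.
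\end{thm}

\begin{proof}
We continue to work on $\Hp^2$. Let $\overline\clf$ be the closure of $\clf$ under locally uniform convergence. It is a compact metrizable space. Choose compact sets $\clx_\nu\subseteq\clu$ such that each compact subset of $\clu$ lies in one of them. Let $\clo_\nu$ be the set of maps in $\overline\clf$ with no lift to $\clx_\nu$. It is invariant under automorphisms, open by Montel's theorem, and non-empty by Lemma \ref{lem-section}. By Baire's theorem, it suffices to show that each $\clo_\nu$ is dense.

Fix $c\in\Omega$. Let $\clf_0$ consist of the maps in $\clf$ which tend to $c$ as $z\to\infty$, uniformly in $w$. We first show that $\clf_0$ is dense. Let $f\in\clf$. After a small rotation of the first variable about $i$, there is $R$ such that $K=\{\z\in\Hb^2:|z|\geq R\}$ contains no singular point of $f$. Take $H$ from Lemma \ref{lem-homotopy}, and put
\[
\tau(z)=(1+\ve(-iz)^\kappa)^{-1}.
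\]
This function is $2\kappa$-flat, vanishes at $\infty$, and tends to $1$ uniformly on bounded sets as $\ve\to0$. Hence, for small $\kappa$ and then small $\ve$, the map $H(\cdot,\tau)$ lies in $\clf_0$ and approximates $f$.

In particular, there is $f_1\in\clf_0\cap\clo_\nu$. For $f\in\clf_0$ and real $t$, set
\[
F_t(z,w)=f(z,w)+f_1(z-t,w)-c.
\]
For large $t$, at each point one of the first two terms is close to $c$, so $F_t\in\clf$. As $t\to\infty$, we have $F_t\to f$ and $F_t(z+t,w)\to f_1(z,w)$ locally uniformly. The second limit shows that $F_t\in\clo_\nu$ for large $t$. The first then shows that $\clo_\nu$ is dense.
\end{proof}

We can now answer the questions of Section \ref{sec-intro}.

\begin{thm}\label{thm-main}
Let $n\geq2$.

\textup{(i)} $\bsr H^\infty(\D^n)=\infty$.

\textup{(ii)} Some unimodular row of length three over $H^\infty(\D^n)$ is not the first row of any matrix in $GL_3(H^\infty(\D^n))$.

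\textup{(iii)} Some rank one idempotent in $M_2(H^\infty(\D^n))$ has a range which is not a free module.
\end{thm}

\begin{proof}
In each case, we take $f$ from Theorem \ref{thm-lifting} and regard it as a function on $\D^n$ of the first two variables. By restriction to $\D^2\times\{0\}$, the conclusion of that theorem holds also for maps $g$ defined on $\D^n$. We use the fact that a unimodular row is bounded away from zero.

(i) Let $k\geq1$, and let $f=(a,b)$ come from Example \ref{ex-rank}. The row $(a_1,\ldots,a_k,1-a\cdot b)$ is unimodular. If it were reducible, then $a+(1-a\cdot b)g$ would be bounded away from zero for some $g\in H^\infty(\D^n)^k$. The range of $(f,g)$ would then lie in a compact subset of $\clu$, a contradiction. So there are irreducible unimodular rows of every length $k+1$.

(ii) Let $f=(a,b)$ come from Example \ref{ex-row}. Since $a\cdot b$ is invertible, $a$ is unimodular. If $\left[\begin{smallmatrix}a\\ g\end{smallmatrix}\right]$ were invertible, its determinant would be bounded away from zero. This gives the same contradiction.

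(iii) Let $f$ come from Example \ref{ex-idem}, and consider the idempotent $e\circ f$. If its range were free, it would have a single generator $g$, and $e\circ f=g\,h$ for some row $h$ over $H^\infty(\D^n)$. Taking traces gives $hg=1$. Thus $(e\circ f)g=g$ would be bounded away from zero, which is once more a contradiction.
\end{proof}

\begin{rem}
The Bass stable rank of a unital Banach algebra is at most its topological stable rank \cite{Ri}. In the commutative case, it is finite whenever the maximal ideal space has finite covering dimension \cite{CL}. Hence, for $n\geq2$, the topological stable rank of $H^\infty(\D^n)$ and the covering dimension of its maximal ideal space are both infinite. The length three in (ii) is the least possible, since unimodular rows of length two can be completed over any commutative ring.
\end{rem}

The rows and the idempotent in Theorem \ref{thm-main} come from an extremal argument followed by Baire's theorem. We do not know explicit formulas for them.

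\end{document}
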